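# Order preservation for the stochastic heat equation with noise $u^\gamma$: it holds below $3/4$ and fails above $1/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+u^\gamma\dot W$ with space-time white noise. We prove the comparison theorem, and hence pathwise uniqueness, for an interval of exponents $\gamma<3/4$. This settles a conjecture of Mueller, Mytnik and Perkins. We also prove that both properties fail for all $\gamma$ in a neighbourhood of $1/2$, and for the stochastic Fisher–KPP equation.

## 1. Introduction

Huang and Wang [HW] characterized order preservation for finite systems of stochastic functional equations with almost Lipschitz coefficients. Without jumps, the drifts must be ordered quasi-monotonically, and the noise coefficient of each coordinate must be common to both systems and depend only on that coordinate. The basic infinite system with this structure is

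$$\partial_tu=\tfrac12\partial_x^2u+b(u)+\sigma(u)\dot W,\qquad u\ge0,\quad x\in\mathbb R,\tag{1}$$

where $\dot W$ is space-time white noise. How far from Lipschitz can $\sigma$ be before this structure stops implying order preservation? For finite systems of ordinary SDEs, Hölder exponent $1/2$ suffices [YW, GM]. For (1), the central case is $\sigma(z)=z^\gamma$.

### Previous results

* Pathwise uniqueness holds for $\gamma>3/4$ (Mytnik and Perkins [MP]) and for $\gamma=3/4$ (Li, Xiong and Yang [LXY]).
* For *signed* solutions with $\sigma(z)=|z|^\gamma$, it fails for every $\gamma<3/4$ (Mueller, Mytnik and Perkins [MMP14]).
* For nonnegative solutions with immigration, it fails for $\gamma<1/2$ [BMP] and for $\gamma=1/2$ [C].
* The recent preprint [N] shows that it fails for $\gamma=1/2$ and $b=0$, that is, for super-Brownian motion.

To my knowledge, pathwise uniqueness of nonnegative solutions had not been decided for any $\gamma\in(1/2,3/4)$. Mueller, Mytnik and Perkins [MMP17, Section 1] conjectured that it holds for $\gamma<3/4$ close to $3/4$. Their heuristic rested on a conjectured power bound for the left tail of $u(t,x)$. We prove both statements.

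### New results

Write $w(x)=e^{-|x|}$ and $\langle f,g\rangle=\int fg$.

**Theorem 1 (comparison below 3/4).** There is $\gamma_1<3/4$ such that the following holds for $\sigma(z)=z^\gamma$ with $\gamma\in(\gamma_1,3/4]$. Let $b\le\bar b$ be Lipschitz and vanish at $0$. Let $u,\bar u$ be nonnegative solutions with these drifts, the same noise and deterministic initial values. Then
$$E\langle (u_t-\bar u_t)^+,w\rangle\le C\langle (u_0-\bar u_0)^+,w\rangle ,$$
where $C$ depends only on $t$ and the Lipschitz constants. In particular, nonnegative solutions are order-preserving, pathwise unique and strong.

**Theorem 2 (left tail).** There are $p\in(0,1/2]$ and $K<\infty$ such that, if $\sigma(z)=z^\gamma$ with $\gamma\in[1/2,3/4]$ and $|b(z)|\le z$, every nonnegative solution satisfies
$$P(0<u(1,0)\le\epsilon\mid\mathcal F_0)\le K\epsilon^p\langle u_0,w\rangle^p\qquad(\epsilon>0).$$

**Theorem 3 (failure around 1/2).** There is $\epsilon_1>0$ with the following property. Let $b$ and $\sigma\ge0$ be continuous with at most linear growth, with $b(0)\ge0$. Suppose $\sigma(z)\sim cz^\gamma$ as $z\downarrow0$, where $c>0$ and $|\gamma-\frac12|<\epsilon_1$. Then for every $T>0$ there is $u_0\in C_c^\infty$, $0\le u_0\le1$, from which no nonnegative solution is strong on $[0,T]$. Consequently pathwise uniqueness and order preservation fail.

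Theorem 3 covers $z^\gamma$ for some $\gamma>1/2$. It also covers the Wright–Fisher noise $\sqrt{z(1-z)^+}$, and thus the stochastic Fisher–KPP equation. I claim no novelty for its special case $\sigma(z)=\sqrt z$, $b=0$. The proof does not use [N], whose method I have not examined.

Thus neither $1/2$ nor $3/4$ is the critical exponent for nonnegative solutions. The constants $\gamma_1$ and $\epsilon_1$ are not explicit, and the exponents between the two ranges remain open.

Sections 3–4 prove Theorems 2 and 1. Sections 5–7 prove Theorem 3 independently.

## 2. Preliminaries

Let $C_{\rm tem}^+$ be the set of continuous $f\ge0$ with $\sup_x e^{-\lambda|x|}f(x)<\infty$ for all $\lambda>0$. A *solution* is a continuous adapted $C^+_{\rm tem}$-valued process satisfying (1) against test functions, for an $(\mathcal F_t)$-white noise $W$. It is *strong* if it is adapted to the completed filtration of $W$. Initial values may be random unless stated otherwise. We write $P_t$ and $p_t$ for the heat semigroup and kernel.

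We use the following standard facts for continuous coefficients of linear growth [S, MP].

* Solutions exist if $\sigma(0)=0\le b(0)$.
* Solutions satisfy the mild form of (1).
* For deterministic $u_0$, $\sup_{t\le T,x}e^{-\lambda|x|}Eu(t,x)^2<\infty$ for all $\lambda>0$.

We also use the Yamada–Watanabe theorem [K]. Two copies of a solution that are conditionally independent given $W$ are solutions in a common filtration, and they coincide only if the solution is strong.

**Zooming.** Put $a=1/(2(1-\gamma))$. The *zoom* of $u$ at $(t,x,r)$ is
$$(s,y)\mapsto r^{-a}u(t+r^2s,x+ry).$$
It solves (1) in the filtration $(\mathcal F_{t+r^2s})$, with coefficients
$$b_r(z)=r^{2-a}b(r^az),\qquad \sigma_r(z)=r^{1/2-a}\sigma(r^az).$$
The coefficient $z^\gamma$ is invariant.

**Lemma 4.** Suppose $|b(z)|+|\sigma(z)|\le3(1+z)$, and put $n=\langle u_0,w\rangle$. Conditionally on $\mathcal F_0$, for $0<t\le5$,
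$$E\langle u_t^2,w^3\rangle\le C(1+n)^2t^{-1/2},\qquad Eu(t,y)^2\le C(1+n)^2t^{-1}e^{3|y|}.$$
If $|b(z)|\le\varepsilon+z$, then $Eu_t\le e^t(P_tu_0+\varepsilon t)$. If $|b(z)|\le z$, then also $Eu_t\ge e^{-t}P_tu_0$.

*Proof.* The first-moment bounds follow from the mild form. We have $P_tw^\lambda\le e^{\lambda^2t/2}w^\lambda$ and $P_tu_0(y)\le Cnt^{-1/2}e^{|y|}$. So $f(t)=E\langle u_t^2,w^3\rangle$ satisfies
$$f(t)\le Cn^2t^{-1/2}+C\int_0^t(t-s)^{-1/2}(1+f(s))\,ds.$$
The singular Gronwall lemma gives the first bound.

Let $g(t)=t\sup_ye^{-3|y|}Eu(t,y)^2$. Split the mild form at $t/2$. On the earlier half, use the first bound and $p_{t-s}(y-z)^2\le Ct^{-1}e^{3|y|-3|z|}$. This gives
$$g(t)\le C(1+n)^2+C\int_0^t(t-s)^{-1/2}g(s)\,ds,$$
and Gronwall's lemma applies again. ∎

## 3. Proof of Theorem 2

The idea is to zoom in on $(1,0)$. At each scale, either the nearby mass tends to disappear, or with probability bounded below it keeps $u(1,0)$ away from zero.

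In this section, expectations are conditional on $\mathcal F_0$. Constants are uniform over $\gamma\in[1/2,3/4]$ and over all solutions with $|b(z)|\le z$. This class is stable under zooms with $r\le1$, and $1\le a\le2$.

Put $U=u(1,0)$ and $n=\langle u_0,w\rangle$. We may assume $n>0$. Let $t_j=1-4^{-j}$. For the zoom at $(t_j,0,2^{-j})$, the analogues of $U$ and $n$ are $2^{aj}U$ and
$$n_j=2^{(a+1)j}\int u(t_j,y)e^{-2^j|y|}dy .$$
Lemma 4 gives $EU\le Cn$ and $En_j\le C8^jn$.

**Lemma 5.** There are $p\in(0,1/2]$ and $\epsilon_0>0$ such that, for each solution, there are events $F_j\in\mathcal F_{t_j}$, $j\ge1$, which cover $\{U\le\epsilon_0\}$ and satisfy
$$\sum_{j\ge1}E[(4^jn_j/n)^p;F_j]\le1.\tag{2}$$

*Proof.* Let $\eta\in(0,1)$ and $S=\inf\{s:\langle u_s,w^2\rangle\le\eta n\}$. Since $n_1\le8\langle u_{3/4},w^2\rangle$, the first-moment bound from time $S$ gives $E[n_1;S\le3/4]\le C\eta n$. By Cauchy–Schwarz,
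$$E(4n_1/n)^{1/2}\le C\eta^{1/2}+CP(S>3/4)^{1/2}.\tag{3}$$
Fix $\eta$ so that the first term is at most $1/2$.

Let $\psi=1/\cosh$, so that $w\le\psi\le2w$ and $|\psi''|\le\psi$. Let $\mathcal N$ be the martingale part of $\langle u,\psi\rangle$. Since $w^2dy$ is a probability measure and $2\gamma\ge1$, Jensen's inequality gives
$$\langle\mathcal N\rangle_{3/4}\ge\int_0^{3/4}\langle u_s,w^2\rangle^{2\gamma}ds\ge\tfrac34(\eta n)^{2\gamma}\quad\text{on }\{S>3/4\}.$$
The process $e^{-3s/2}\langle u_s,\psi\rangle$ is a nonnegative supermartingale. So for $\lambda>2$, $\langle u,\psi\rangle$ reaches $\lambda n$ by time $1$ with probability at most $C/\lambda$. Until it does, $|\mathcal N|\le C\lambda n$. Hence
$$P(S>3/4)\le C/\lambda+C\lambda^2\eta^{-2}n^{2-2\gamma}.$$
Choose $\lambda$ large and then $n_*>0$ small, so that the right side of (3) is at most $1$ whenever $n\le n_*$.

*Case 1: $n\le n_*$ or $S=0$.* Take $F_1=\Omega$ and all other $F_j$ empty. Then (3) and Jensen's inequality give (2) for every $p\le1/2$.

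*Case 2: $n>n_*$ and $\langle u_0,w^2\rangle>\eta n$.* Now $u_0$ has mass at least $\eta n/2$ in $\{|y|\le\log(2/\eta)\}$, so $P_1u_0(0)\ge cn$. Let $M_j=P_{1-t_j}u_{t_j}(0)$. Then $M_j\to U$, and $EM_j\ge2c_1n$ for some $c_1>0$. Moreover,
$$M_j-M_{j-1}=\int_{t_{j-1}}^{t_j}\!\int p_{1-s}(y)\big(b(u)\,dy\,ds+u^\gamma\,W(ds,dy)\big).$$
Lemma 4 and $n>n_*$ give
$$E(M_j-M_{j-1})^2\le C_12^{-j}n^2.$$
Here we use the integrated bound for $j=1$ and the pointwise bound for $j\ge2$. Thus $EM_j^2\le Cn^2$. By the Paley–Zygmund inequality, $P(M_j\ge c_1n)\ge2c_2>0$ for all $j$.

Choose $J\ge1$ with $\sum_{j>J}2^{-j/4}<c_1/2$ and $\sum_{j>J}C_12^{-j/2}<c_2$. Let $F_j=\emptyset$ for $j<J$, and
$$F_J=\{M_J<c_1n\},\qquad F_j=\{|M_j-M_{j-1}|>2^{-j/4}n\}\quad(j>J).$$
Outside these events, $U>\epsilon_0:=c_1n_*/2$. Also $P(F_j)\le\pi_j$, where $\pi_J=1-2c_2$ and $\pi_j=C_12^{-j/2}$ for $j>J$.

By Hölder's inequality, the sum in (2) is at most $\sum_{j\ge J}(C32^j)^p\pi_j^{1-p}$. As $p\downarrow0$, this tends to $\sum\pi_j<1$. Fix $p$ small enough. ∎

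Let $\Psi(\epsilon)$ be the smallest constant such that
$$E[(U/\epsilon)^p;U\le\epsilon]\le\Psi(\epsilon)(\epsilon n)^p$$
for all solutions in our class. Since $EU\le Cn$, we have $\Psi(\epsilon)\le C\epsilon^{-2p}$.

For $\epsilon\le\epsilon_0$, apply this definition to the $j$-th zoom on $F_j$:
$$E[(U/\epsilon)^p;U\le\epsilon]\le\sum_j\Psi(2^{aj}\epsilon)\,E[(2^{aj}\epsilon n_j)^p;F_j].$$
By (2), $\Psi(\epsilon)\le\sup_{\epsilon'\ge2\epsilon}\Psi(\epsilon')$. Induction over dyadic ranges of $\epsilon$ gives $\sup\Psi\le C\epsilon_0^{-2p}$. Therefore $P(\epsilon/2<U\le\epsilon)\le C(\epsilon n)^p$. Summing over $\epsilon,\epsilon/2,\epsilon/4,\dots$ proves Theorem 2. ∎

## 4. Proof of Theorem 1

We combine Theorem 2 with the short-time linear comparison method of [LXY]. Take $\gamma_1=3/4-p/8$. Let $\Lambda\ge1$ be a Lipschitz constant for $b$ and $\bar b$. Fix $t>0$, and write $\|f\|^2=\langle f^2,w\rangle$. Constants in the error estimates may depend on $t$, $\Lambda$ and the initial values.

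For $0<s\le t$, put $r^2=s\wedge\Lambda^{-1}$ and apply Theorem 2 to the zoom at $(s-r^2,x,r)$. Its initial value, paired with $w$, has mean at most $Cr^{-a}e^{|x|/2}$. Since $ap\le1$,
$$P(0<u(s,x)\le\epsilon)\le C\epsilon^ps^{-1}e^{|x|/2}.\tag{4}$$
The same holds for $\bar u$.

We need the positivity of linear equations; see [LXY, Proposition 2.1], and compare [S]. Let $k$ be bounded and predictable. Let the initial value and the predictable source $G$ be square integrable for $\|\cdot\|$. Then
$$\partial_sZ=\tfrac12\partial_x^2Z+G+kZ\dot W\tag{5}$$
has a unique solution with $\sup_sE\|Z_s\|^2<\infty$, and it is nonnegative if the data are. Comparing with the solution whose data are the positive parts, we get
$$E\langle Z_{s+h}^+,w\rangle\le e^{h/2}\Big(E\langle Z_s^+,w\rangle+\int_s^{s+h}E\langle G_v^+,w\rangle dv\Big).\tag{6}$$

Let $h=t/N$, and define $\epsilon$ by $\epsilon^{1-\gamma}=h^{1/4}$. Put
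$$D_s=e^{\Lambda s}(u_s-\bar u_s),\qquad k=\frac{u^\gamma-\bar u^\gamma}{u-\bar u}\,1_{\{u\ne\bar u,\ u\vee\bar u>\epsilon\}}.$$
The quotient is at most $(u\vee\bar u)^{\gamma-1}$, so $0\le k\le h^{-1/4}$. We have
$$\partial_sD=\tfrac12\partial_x^2D+G+(kD+\varrho)\dot W,$$
where
$$G=\Lambda D+e^{\Lambda s}(b(u)-\bar b(\bar u))\le2\Lambda D^+,\qquad |\varrho|\le C\epsilon^\gamma1_{\{0<u\vee\bar u\le\epsilon\}}.$$
By (4), $E\|\varrho_s\|^2\le C\epsilon^{2\gamma}\min(1,\epsilon^p/s)$.

On $[jh,(j+1)h]$, let $Z$ solve (5) with these $G$ and $k$, and with $Z_{jh}=D_{jh}$. The error $\Theta=D-Z$ satisfies
$$E\|\Theta_s\|^2\le C\int_{jh}^s(s-v)^{-1/2}\big(h^{-1/2}E\|\Theta_v\|^2+E\|\varrho_v\|^2\big)dv.$$
Rescale time by $h$ and apply the singular Gronwall lemma. This gives
$$E\|\Theta_{(j+1)h}\|^2\le Ch^{1/2}\sup_{jh\le v\le(j+1)h}E\|\varrho_v\|^2 .$$
Since $h^{1/4}\epsilon^\gamma=\epsilon$, the errors $e_j=E\langle|\Theta_{(j+1)h}|,w\rangle$ obey
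$$\sum_{j<N}e_j\le C\epsilon+C\epsilon^{1+p/2}\sum_{j=1}^{N}(jh)^{-1/2}\le C\epsilon+C\epsilon^{4\gamma-3+p/2}.$$
This tends to $0$ as $N\to\infty$, because $\gamma>\gamma_1$.

Let $y(s)=E\langle D_s^+,w\rangle$. Iterating (6) and letting $N\to\infty$ gives
$$y(t)\le e^{t/2}\Big(y(0)+2\Lambda\int_0^ty(s)\,ds\Big).$$
Gronwall's lemma proves the inequality in Theorem 1. The remaining claims follow from continuity and the Yamada–Watanabe theorem. ∎

## 5. One isolated cluster produces many

The proof of Theorem 3 is an induction over scales. We resample the noise where the solution is tiny, and show that the effect persists up to a fixed scale. Two facts drive the induction.

* An isolated cluster of mass splits into about $L^\beta$ simultaneous isolated clusters that are $L$ times smaller. Discrepancies in these add in quadratic variation.
* A small discrepancy in the mass of an isolated cluster becomes large with probability almost proportional to its size.

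The power gained in the first beats the loss in the second. From now on, $c$ and $C$ are universal constants and $R$ is a large parameter.

### Facts about super-Brownian motion

Super-Brownian motion $Z$ solves (1) with $b=0$ and $\sigma(z)=\sqrt z$. We use the following from [P].

* $Ee^{-\langle Z_s,\phi\rangle}=e^{-\langle Z_0,V^\phi_s\rangle}$, where $\partial_sV=\frac12V''-\frac12V^2$ and $V_0=\phi$. Also $V_s^\phi\le\min(2/s,P_s\phi)$.
* Given $Z_s$, the measure $Z_{s+1}$ is a Poisson sum of clusters with intensity $\int Z_s(dy)\mathbb N_y$. Each $\mathbb N_y$ has total mass $2$. A cluster has compact support and exponentially distributed mass.

Fix $\ell$ such that
$$p_0=\mathbb N_0\big(\text{mass}\in[1,2],\ \text{support}\subset[2-\ell,\ell-2]\big)>0.$$

Let $F(y)=-\log P_{\delta_y}(Z(1,0)=0)$. Let $-\lambda_0$ be the top eigenvalue of $\frac12\partial_y^2-\frac y2\partial_y-F$ in $L^2$ of the standard Gaussian measure. We use two results of [MMP17]:

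* $1/2<\lambda_0<1$.
* The boundary of $\{y:Z(1,y)>0\}$ has Hausdorff dimension at most $2-2\lambda_0$ almost surely. In particular, it is Lebesgue-null.

### The fragmentation lemma

A measure $\mu$ is *good* if
$$\mu([-\ell,\ell])\ge\tfrac14,\qquad\langle\mu,w\rangle\le8,\qquad\int_{|y|>\ell}w\,d\mu\le e^{-2R}.$$
It is *very good* if
$$\mu((-\ell,\ell))>\tfrac12,\qquad\langle\mu,w\rangle<4,\qquad\int_{|y|\ge\ell}w\,d\mu<\tfrac12e^{-2R}.$$
Multiplying a very good measure by a number in $[\frac12,2]$ gives a good one. We identify densities with measures.

For $\varepsilon\le1$, call $(b,\sigma)$ *$\varepsilon$-close* if $\sigma\ge0$ and
$$|b(z)|+|\sigma(z)-\sqrt z|\le\varepsilon(1+z)\qquad(z\ge0).$$
This implies $|\sigma(z)^2-z|\le2\varepsilon(1+z)^2$.

**Lemma 6.** There are $\beta,c_0\in(0,1)$ such that, for all large $R$, there exist $\varepsilon>0$ and $L$ with $R^{1/4}\le2\log L\le R^{1/2}$ and the following property. Let $Y$ be a solution with $\varepsilon$-close coefficients and almost surely good $Y_0$. Then the sets
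$$G_t=\{|x|\le R/10:\ LY(t,x+\cdot/L)\text{ is very good}\}$$
satisfy $\int_1^2P(|G_t|>L^{\beta-1})\,dt\ge c_0$.

*Proof.* **Step 1: choice of $\beta$ and $L$.** Let $\phi$ equal $2$ on $[-1,1]$, $\infty$ on $\{1<|y|\le4R\}$, and $0$ elsewhere. Infinite data are understood through monotone limits. With $V=V^\phi$ and $\xi$ a Brownian motion, put
$$\alpha(s)=\int_{-1}^1E_y\exp\Big(-\int_0^sV_v(\xi_v)dv\Big)dy,\qquad A(s)=\int_0^s\alpha(v)\,dv.$$
Then $\alpha$ is nonincreasing and at most $2$. Since $V_v\le2/v$, we have $\alpha(2s)\ge\alpha(s)/4$.

Let $F_\eta(y)=-\log P_{\delta_y}(Z_1([-\eta,\eta])=0)\le2$. Since the boundary above is null, $F_\eta\downarrow F$ almost everywhere as $\eta\downarrow0$. By the Rayleigh formula and $\lambda_0<1$, we can fix $\eta$ and a bounded interval containing $[-2,2]$ on which $-\frac12\partial_y^2+\frac y2\partial_y+F_\eta$ has principal Dirichlet eigenvalue $1-\beta\in(0,1)$. Its positive eigenfunction gives, for the Ornstein–Uhlenbeck process $O$,
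$$E_y\exp\Big(-\int_0^tF_\eta(O_v)dv\Big)\ge ce^{-(1-\beta)t}\qquad(|y|\le1).$$

Put $s_0=(4R/\eta)^2$. We bound $V$ in three ranges.

* For $v\le1$ and $|y|\le\frac12$, $V_v(y)\le C$. This follows by comparison with the supersolution $2+6(1-y)^{-2}+6(1+y)^{-2}$.
* For $1\le v\le s_0$, $V_v\le2/v$.
* For $v\ge s_0$, scaling gives $V_v(y)\le v^{-1}F_\eta(y/\sqrt v)$.

Require $|\xi|\le\frac12$ on $[0,1]$ and $|\xi_{s_0}|\le\sqrt{s_0}$. Since $e^{-t/2}\xi_{e^t}$ is an Ornstein–Uhlenbeck process, we obtain
$$s\alpha(s)\ge cR^{-4}s^\beta\qquad(s\ge s_0).\tag{7}$$

Let $T_1=e^{R^{1/4}}$ and $T_2=e^{R^{1/2}}$. Since $s\alpha(s)\le A(s)\le2s$, for large $R$ we have $A(T_2)/A(T_1)\ge(T_2/T_1)^{\beta/2}$. By the mean value theorem in logarithmic coordinates, some $T\in[T_1,T_2]$ satisfies
$$A(T)\le(2/\beta)\,T\alpha(T).\tag{8}$$
Set $L=\sqrt T$.

**Step 2: counting clusters.** First let $Y$ be super-Brownian motion from a good measure $\mu$, and fix $t\in[1,2]$. Write $Y=Y^{\rm in}+Y^{\rm out}$, where the independent summands start from the restrictions of $\mu$ to $[-\ell,\ell]$ and to its complement. Let $Z(v,y)=LY^{\rm in}(v/T,y/L)$. Its initial mass $M$ lies in $[cT,CT]$.

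Put $s=tT-1$ and $I_x=[x-1,x+1]$. Let $E_x$ be the event that:

* $Z_s$ does not charge $\{1<|y-x|\le4R\}$;
* exactly one cluster of $Z_{s+1}$ is rooted in $I_x$ at time $s$;
* this cluster has mass in $[1,2]$ and lies within $\ell-2$ of its root.

With $\phi_x=\phi(\cdot-x)$,
$$P(E_x\mid Z_s)=p_0Z_s(I_x)e^{-\langle Z_s,\phi_x\rangle}.$$
If $|x-x'|>2$, then $E_x$ and $E_{x'}$ are conditionally independent given $Z_s$.

Let $S^x_{v,s}$ be the evolution operator of $\frac12\partial_y^2-V^{\phi_x}$, and let $U_v^x=S^x_{0,v}1_{I_x}$. By Feynman–Kac and time reversal, $\int U_v^x(z)\,dx=\alpha(v)$ for every $z$. Differentiating the Laplace functional once gives
$$P(E_x)=p_0\langle Z_0,U_s^x\rangle e^{-\langle Z_0,V_s^{\phi_x}\rangle}.$$
Differentiating twice, and using $V^{\phi_x+\phi_{x'}}\ge V^{\phi_x}\vee V^{\phi_{x'}}$, gives for $|x-x'|>2$
$$P(E_x\cap E_{x'})\le p_0^2\Big(\langle Z_0,U^x_s\rangle\langle Z_0,U_s^{x'}\rangle+\int_0^s\langle Z_0,S^x_{v,s}(U_v^xU_v^{x'})\rangle\,dv\Big).$$

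Let $N=\int1_{E_x}dx$. Since $\langle Z_0,V_s^{\phi_x}\rangle\le2M/s\le C$, we have $EN\asymp T\alpha(T)$. Integrate the second bound first in $x'$ and then in $x$. By (7) and (8),
$$EN^2\le4EN+CM^2\alpha(s)^2+CM\alpha(s)A(s)\le C(T\alpha(T))^2.$$
The Paley–Zygmund inequality and (7) give $P(N\ge2L^\beta)\ge c$ for large $R$.

**Step 3: removing distant mass.** We discard two sets of $x$.

* On $E_x$ we have $Z_{s+1}([x-\ell,x+\ell])\ge1$. So the set of $x$ with $E_x$ and $|x|>LR/10$ has expected measure at most $CTe^{-R/10}$.
* Let $\Gamma_x$ be the integral of $w(\cdot-x)$ against the clusters rooted more than $4R$ from $x$. Then $E\int\Gamma_xdx\le CTe^{-4R}$. So $\{x:\Gamma_x>e^{-3R}\}$ has expected measure at most $CTe^{-R}$.

Both bounds tend to $0$ as $R\to\infty$.

Next take $g=e^{4R}w^4$. Then $V_t^g\le\min(2,Ce^{4R}w^4)\le Ce^Rw$, so
$$P(\langle Y^{\rm out}_t,g\rangle>1)\le2\langle Y_0^{\rm out},V_t^g\rangle\le Ce^{-R}.$$
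Off this event, for all $|x|\le R/10$,
$$L^2\int e^{-L|y-x|}Y_t^{\rm out}(dy)\le L^2e^{0.4R-4R}\le e^{-3R}.$$
Every remaining $x$ with $E_x$ then has $x/L\in G_t$. Hence $P(|G_t|>L^{\beta-1})\ge2c_0$ for a universal $c_0$, uniformly over good $\mu$ and $t\in[1,2]$.

**Step 4: close coefficients.** Fix $R$. Topologize measures by weak convergence of $w^2\mu$. The good measures form a compact set. For fixed $x$, the condition defining $x\in G_t$ is open in $Y_t$. By Fatou's lemma, so is the condition $|G_t|>L^{\beta-1}$.

Suppose the lemma fails for solutions $Y^k$ with $\varepsilon_k\to0$. Along a subsequence, $Y_0^k$ converges in law to a random good measure. Let $g=w^2f$ with $f\ge0$ bounded and continuous. Itô's formula for $\exp(-\langle Y^k_v,V^g_{t-v}\rangle)$, together with $V^g\le Cw^2$ and Lemma 4, gives
$$\big|Ee^{-\langle Y^k_t,g\rangle}-Ee^{-\langle Y^k_0,V_t^g\rangle}\big|=O(\varepsilon_k).$$
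So $Y_t^k$ converges in law to super-Brownian motion at time $t$, started from that random measure. The portmanteau theorem and Fatou's lemma in $t$ contradict Step 3. ∎

## 6. Discrepancies pass to the next scale

As $R\to\infty$, $R$ is smaller than every positive power of $L$. Set
$$\delta=e^{-R/2},\qquad q=5L^{-2}.$$
Then $\delta$ is smaller than every power of $1/L$.

A *pair* consists of solutions $X,Y$ of the same equation, with $\sigma\ge0$, in one filtration. Their noises have a predictable correlation $\rho(t,y)\in\{0,1\}$, meaning that $d\langle W^X(f),W^Y(g)\rangle_t=\langle\rho_t,fg\rangle dt$. Define
$$\Delta=\sigma(X)^2+\sigma(Y)^2-2\rho\,\sigma(X)\sigma(Y),\qquad D_t=\int_0^t\!\int_{|y|\le R+1}\Delta .$$
Note that $\Delta\ge(\sigma(X)-\sigma(Y))^2$. A zoom with ratio $r$ multiplies space-time integrals of $\Delta$ by $r^{-2a-2}$.

A pair *starts well* if $Y_0$ is good and $\langle X_0,w\rangle\le10$. It is *separating* if
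$$P(D_5\ge\delta\mid\mathcal F_0)\ge q$$
almost surely on the event that it starts well.

**Proposition 7.** Take $R$ large, then $\varepsilon$ small and $H$ large. A pair with $\varepsilon$-close coefficients is separating if either of the following holds:

(a) $\rho=0$ wherever $0<Y\le H$;

(b) $\frac12\le L^{a-1}\le2$, and its zooms at $(t,x,1/L)$ are separating for all $t\in[1,2]$ and $x\in\mathbb R$.

*Proof.* Suppose not. After conditioning on an $\mathcal F_0$-event, which preserves the hypotheses, the pair starts well and $P(D_5\ge\delta\mid\mathcal F_0)<q$ almost surely.

**Step 1: reduction to two real processes.** Let
$$\mathcal E_t=\int_0^t\Big(\int_{R\le|y|\le R+1}Y\,dy+\varepsilon\int_{|y|\le R+1}(1+X+Y)^2dy\Big)ds,$$
and $\tau=\inf\{t:D_t\vee\mathcal E_t\ge\delta\}$. For $s\le5$ we have $P_s1_{\{R\le|\cdot|\le R+1\}}(y)\le Ce^{-||y|-R|}$. So goodness and Lemma 4 give $E[\mathcal E_5\mid\mathcal F_0]\le Ce^{-R}$ for small $\varepsilon$. Therefore
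$$P(\tau\le5\mid\mathcal F_0)\le2q.\tag{9}$$

Take a smooth cutoff $1_{[-R,R]}\le\chi\le1_{[-R-1,R+1]}$ with $|\chi''|\le C$. Set
$$B=\langle Y,\chi\rangle,\qquad m=\langle X-Y,\chi\rangle ,$$
and let $N$ and $M$ be their respective martingale parts. Write $\simeq$ for equality up to a process of total variation at most $C\delta$ on $[0,\tau\wedge5]$.

We have
$$(\sqrt X-\sqrt Y)^2\le2\Delta+8\varepsilon(1+X+Y)^2,\qquad X\le2Y+2(\sqrt X-\sqrt Y)^2.$$
So, up to time $\tau\wedge5$, the integral of $(\sqrt X-\sqrt Y)^2$ over $|y|\le R+1$ is at most $C\delta$. The same holds for the integral of $X+Y$ over $R\le|y|\le R+1$. It follows that
$$B\simeq B_0+N,\quad m\simeq m_0+M,\quad \langle N\rangle\simeq\int B\,dt,\quad\langle M,N\rangle\simeq\frac12\int m\,dt.\tag{10}$$
The last relation is the key one. It comes from the identity
$$\rho\,\sigma(X)\sigma(Y)-\sigma(Y)^2=\tfrac12\big(\sigma(X)^2-\sigma(Y)^2-\Delta\big).$$

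Also $\langle M\rangle_t=\int_0^t\langle\Delta,\chi^2\rangle\le\delta$ for $t\le\tau$. Since $\frac14\le B_0\le C$, (10) gives $E[\sup_{t\le\tau\wedge5}B_t^2\mid\mathcal F_0]\le C$.

Since $|X-Y|\le(\sqrt X-\sqrt Y)^2+2\sqrt Y|\sqrt X-\sqrt Y|$, every interval $I\subset[0,\tau\wedge5]$ satisfies
$$\int_I\langle|X-Y|,\chi\rangle\,ds\le C\delta+C\Big(\delta\int_IB\,ds\Big)^{1/2}.\tag{11}$$

By the Burkholder–Davis–Gundy inequality, $m^*=\sup_{t\le\tau\wedge5}|m_t-m_0|$ has $L^k$ norm at most $C_k\sqrt\delta$, conditionally on $\mathcal F_0$. On $\{\tau>5\}$ we have $|m_0|\le m^*+\int_0^1|m_s|ds$. Taking conditional expectations and using (9) and (11) gives $|m_0|\le C\sqrt\delta$. Hence
$$\bar m:=\sup_{t\le\tau\wedge5}|m_t|\quad\text{satisfies}\quad\|\bar m\|_{L^k}\le C_k\sqrt\delta\quad(k<\infty).\tag{12}$$

**Step 2: case (a).** Here $Y\le\Delta+2\varepsilon(1+Y)^2+Y^2/H$ pointwise. By Lemma 4,
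$$E\Big[\int_0^1B\,ds;\tau>5\Big]\le3\delta+C_R/H,$$
where $C_R$ depends only on $R$. By (9) and (10), the left side is at least $\frac14-C\delta-C\sqrt q$. This is a contradiction for large $R$ and $H$. From now on assume (b).

**Step 3: small discrepancies add up.** Let $G'_t$ be the set of $|x|\le R/10$ for which the zoom at $(t,x,1/L)$ starts well. For $x\in G_t$, the zoomed initial value of $Y$ is good, and that of $X$ has $w$-integral at most
$$8+2L^2\langle|X_t-Y_t|,\chi\rangle+2L^2e^{-L}\langle X_t,w\rangle .$$
By (9), (11) and Lemma 4, this exceeds $10$ only on a subset of $[1,2]\times\Omega$ whose measure tends to $0$ as $R\to\infty$. So Lemma 6 gives
$$\int_1^2P(\Omega_t)\,dt\ge c_0/2,\qquad\Omega_t=\{|G_t'|>L^{\beta-1}\}\in\mathcal F_t.$$

On $\Omega_t$, let $\xi_t$ be the fraction of $x\in G'_t$ for which the zoomed pair has $D_5\ge\delta$. Off $\Omega_t$, let $\xi_t=0$. By (b) and Fubini's theorem, $E[\xi_t\mid\mathcal F_t]\ge q1_{\Omega_t}$.

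Put $Q_t=\int_0^t\int_{-R}^R\Delta$ and $\kappa=L^{\beta/2-4}$. Each zoomed box has duration $q$ and width $(2R+2)/L$. Integrating over $x$,
$$Q_{t+q}-Q_t\ge\frac{L}{2R+2}\,L^{\beta-1}\xi_t\,\delta L^{-2a-2}\ge\kappa\delta\,\xi_t .$$
So $\Sigma_t=\min(Q_t/(\kappa\delta),2)$ satisfies $\Sigma_{t+q}-\Sigma_t\ge\xi_t1_{\{\Sigma_t\le1\}}$. Integrating over $t\in[1,2]$ and taking expectations,
$$qE\Sigma_3\ge q\big(c_0/2-P(\Sigma_3>1)\big).$$
Hence $E\Sigma_3\ge c_0/4$.

Let $S$ be the minimum of $3$, $\tau$, the time when $\langle M\rangle$ reaches $2\kappa\delta$, and the time when $B$ reaches a large universal constant $K$. Since $\langle M\rangle\ge Q$, (9) and the bound on $B$ give $EM_S^2\ge c\kappa\delta$. Also $EM_S^4\le C(\kappa\delta)^2$. By Hölder's inequality, $E|M_S|\ge c\sqrt{\kappa\delta}$.

Now $E|m_0+M_S|$ is at least $E|m_0|$, and also at least $E|M_S|-E|m_0|$. It is therefore at least $\frac12E|M_S|$. By (10),
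$$E|m_S|\ge c\sqrt{\kappa\delta}.\tag{13}$$

**Step 4: amplification.** For $t\le4$ and $z>0$, let
$$f(t,z)=\int_0^{4-t}s^{-1}e^{-2z/s}\,ds.$$
Direct differentiation gives
$$\partial_tf+\tfrac z2\partial_z^2f+\tfrac12\partial_zf=0,\qquad f(4,z)=0.$$
Put $\zeta=L^{-4}$. For $z\ge\zeta$ we have $f\le C\log L$, $|\partial_zf|\le\zeta^{-1}$ and $|\partial_z^2f|\le\zeta^{-2}$. Let
$$\theta=\inf\{t\ge S:B_t\le\zeta\}\wedge\tau\wedge4.$$

By (10) and Itô's formula, $m_tf(t,B_t\vee\zeta)$ is a martingale on $[S,\theta]$, up to an error of size at most $C\delta\zeta^{-2}(1+\bar m)$. If $B_S\le\zeta$, this interval is a single point. Multiply by the sign of $m_S$, and use $f(S,B_S\vee\zeta)\ge f(3,K)>0$. With (13), this gives
$$c\sqrt{\kappa\delta}\le C\log L\cdot E[|m_\theta|;\theta<4]+C\delta L^8.\tag{14}$$

Since $m\simeq m_0+M$, optional stopping at $s\wedge\tau$, averaged over $s\in[4,5]$, yields
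$$E[|m_\theta|;\theta<4]\le C\delta+E[\bar m;\tau\le5]+E\Big[\int_4^5|m_s|ds;\ \theta<4,\ \tau>5\Big].$$
By (9), (12) and Hölder's inequality with $k=16/\beta$, the middle term is at most $C\sqrt\delta L^{\beta/8-2}$.

On $\{\theta<4\wedge\tau\}$ we have $B_\theta\le\zeta$. So $E[B_{s\wedge\tau};\theta<4\wedge\tau]\le\zeta+C\delta$ for $s\in[4,5]$. By (11), the last term is at most $C\sqrt\delta L^{-2}$.

Dividing (14) by $\sqrt\delta$, we obtain
$$cL^{\beta/4-2}\le CL^{\beta/8-2}\log L+C\sqrt\delta\,L^8.$$
This is false for large $R$. ∎

## 7. Proof of Theorem 3

Fix $R,L,\varepsilon,H$ as in Proposition 7. Choose $\epsilon_1$ so that $|\gamma-\frac12|<\epsilon_1$ implies
$$a<2,\qquad\tfrac12\le L^{a-1}\le2,\qquad|z^\gamma-\sqrt z|\le\tfrac\varepsilon2(1+z)\quad(z\ge0).$$

Multiplying $u$ by a constant, we may assume $\sigma(z)\sim z^\gamma$. By linear growth, $|\sigma(z)-z^\gamma|\le\frac\varepsilon4z^\gamma+C'z$ for some $C'$. Hence, after increasing $C'$,
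$$|\sigma_r(z)-z^\gamma|\le\tfrac\varepsilon4z^\gamma+C'r^{1/2}z,\qquad|b_r(z)|\le C'(r^{2-a}+r^2z).$$
So $(b_r,\sigma_r)$ is $\varepsilon$-close for all $r\le r_0$, for some $r_0>0$.

Take $r\le r_0$ with $5r^2\le T$. Let $u_0(y)=r^ag(y/r)$, where $g\in C_c^\infty$ is good. By decreasing $r$, we can make $u_0$ as small as we wish.

Suppose $Y=\Phi(W)$ is a strong solution from $u_0$ on $[0,T]$. Let $W'$ be an independent white noise. For $\eta>0$, define
$$\rho=1-1_{\{0<Y\le\eta\}},\qquad W^\eta=\rho W+(1-\rho)W',\qquad X^\eta=\Phi(W^\eta).$$
By Lévy's characterization, $W^\eta$ is a white noise in the filtration of $(W,W')$. So $(X^\eta,Y)$ is a pair with correlation $\rho$.

Consider its zooms with ratio $rL^{-k}$ whose time interval $[0,5]$ corresponds to a subinterval of $[0,T]$. When $k$ is so large that $\eta(rL^{-k})^{-a}\ge H$, all of them are separating by Proposition 7(a). By Proposition 7(b) and downward induction on $k$, the zoom at $(0,0,r)$ is separating. It starts well, so
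$$P\Big(\int_0^{5r^2}\!\!\int_{|y|\le(R+1)r}\Delta\ \ge\ \delta r^{2a+2}\Big)\ge q\qquad\text{for every }\eta>0.\tag{15}$$

On the other hand, view a white noise as an element of $\mathbb R^{\mathbb N}$ through an orthonormal basis. By dominated convergence, $W^\eta\to W$ in probability as $\eta\downarrow0$. All these noises have the same law. By Lusin's theorem, $\Phi$ is continuous on compact sets of probability arbitrarily close to one. Hence $X^\eta\to Y$ locally uniformly, in probability. Since
$$\Delta=(\sigma(X^\eta)-\sigma(Y))^2+2\sigma(X^\eta)\sigma(Y)1_{\{0<Y\le\eta\}},$$
the integral in (15) tends to $0$ in probability. This is a contradiction, so no solution from $u_0$ is strong on $[0,T]$.

Solutions from $u_0$ exist. Two copies of any one of them, conditionally independent given the noise, therefore differ with positive probability. They have the same initial value and the same noise, so pathwise uniqueness and order preservation both fail. ∎
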